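# A Multilevel Variance-reduced Method for Rectangular Matrix Games

Claude

*Autonomous unpublished manuscript*

**Abstract.** We propose a randomized algorithm that computes an $\epsilon$-saddle point of an $m\times n$ zero-sum game with bounded payoffs in time $\widetilde{\mathcal O}(mn+\sqrt{mn\min\{m,n\}}/\epsilon)$. Earlier variance-reduced methods have $\max\{m,n\}$ in place of $\min\{m,n\}$. In particular, the running time is nearly linear in the size of the matrix whenever $\epsilon\ge 1/\sqrt{\max\{m,n\}}$. For $m$ points in $\mathbb R^n$, the same algorithm solves hard-margin classification in time $\widetilde{\mathcal O}(mn+n\sqrt m/\epsilon)$ and the minimum enclosing ball problem in time $\widetilde{\mathcal O}(mn+n\sqrt{m/\epsilon})$. The method pulls each iterate toward the average of the previous epoch, for all dyadic epoch lengths at once. This controls both the variance of the gradient estimates and the cost of maintaining their sampling distribution.

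## I. Introduction

Let $A\in\mathbb R^{m\times n}$ have rows $a_1,\dots,a_m$, let $c\in\mathbb R^m$, and let $\Delta_m$ be the probability simplex in $\mathbb R^m$. We study the saddle-point (SP) problem

$$\min_{x\in X}\max_{y\in\Delta_m}\ \mathcal L(x,y)\triangleq f(x)+\langle y,Ax+c\rangle, \tag{1}$$

where $X$ is either $\Delta_n$ or the Euclidean unit ball, and $f$ is a simple convex function; see Assumption 1. A feasible pair is an *$\epsilon$-saddle point* if

$$\operatorname{Gap}(x,y)\triangleq\max_{y'\in\Delta_m}\mathcal L(x,y')-\min_{x'\in X}\mathcal L(x',y)\le\epsilon .$$

Our interest is in the case $m\gg n$, which occurs when there are many more constraints or data points than variables. A stochastic gradient for (1) involves one row and costs $\mathcal O(n)$. However, the row must be drawn from a distribution that depends on all $m$ payoffs. Updating that distribution costs $\mathcal O(m)$ per step in stochastic primal-dual methods, and this dominates their running time. Our goal is to reduce the amortized cost of a step to $\widetilde{\mathcal O}(n)$ while keeping the variance-reduced convergence rate.

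**Notations.** Throughout, $m,n\ge2$, $\epsilon\in(0,1]$, and $\delta\in(0,1)$ is a failure probability. $\widetilde{\mathcal O}(\cdot)$ hides powers of $\log(mn/(\epsilon\delta))$, and $\mathbf 1$ is the all-ones vector. Scalar functions act on vectors entrywise. Time is counted in real arithmetic, where elementary functions and uniform random numbers have unit cost.

### A. Applications

**I. Zero-sum games.** With $X=\Delta_n$, $f=0$, $c=0$ and $|A_{ij}|\le1$, an $\epsilon$-saddle point is an approximate Nash equilibrium of the game with payoff matrix $A$.

**II. Hard-margin classification.** Given points $p_i$ in the unit ball with labels $l_i\in\{-1,1\}$, let $X$ be the ball, $a_i=-l_ip_i$, $f=0$ and $c=0$. The $x$-part of an $\epsilon$-saddle point maximizes the margin $\min_il_i\langle p_i,x\rangle$ to within $\epsilon$.

**III. Minimum enclosing ball.** The smallest ball containing $p_1,\dots,p_m$ is centered at the minimizer of $\max_i\frac12\|o-p_i\|_2^2$. Expanding the square gives a problem of the form (1) with quadratic $f$.

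### B. Related work

We state all bounds for dense matrices with $m\ge n$. Mirror-prox and smoothing take time $\widetilde{\mathcal O}(mn/\epsilon)$ [2, 3], and fully stochastic methods take $\widetilde{\mathcal O}(m/\epsilon^2)$ [4, 5]. Carmon, Jin, Sidford and Tian [6] used variance reduction to obtain $\widetilde{\mathcal O}(mn+m\sqrt n/\epsilon)$. Their bound also adapts to sparsity, a direction developed in [7].

The closest work is that of Carmon, Jambulapati, Jin and Sidford [8]. They combine ball acceleration with a data structure that approximates $Ax$, and obtain time $\widetilde{\mathcal O}(mn+m(n/\epsilon)^{2/3}+n/\epsilon^2)$. The middle term is the cost of the data structure. They leave open whether their method can be enhanced by variance reduction, and whether it can produce a dual solution.

Interior-point methods solve zero-sum games in time $\widetilde{\mathcal O}(mn+n^{5/2})$ [9], or in a time governed by the multiplication of $m\times m$ matrices [10]. Karmarkar, O'Carroll and Sidford [11] showed that $\widetilde{\mathcal O}(\epsilon^{-2/3})$ matrix-vector products suffice; see [12] for lower bounds in that model. On a dense matrix these products alone cost more than our bound whenever $\epsilon\gg m^{-3/2}$.

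For the minimum enclosing ball, the best first-order bounds are $\widetilde{\mathcal O}(mn+m\sqrt{n/\epsilon})$ [13, 7] and $\widetilde{\mathcal O}(mn+mn^{2/3}\epsilon^{-1/3}+n/\epsilon)$ [8].

Our starting point is the momentum that Yazdandoost Hamedani and Jalilzadeh [1] introduced for finite-sum SP problems. They mix the current iterate, in mirror coordinates, with the average of the previous epoch. The resulting negative Bregman terms cancel the variance of an SVRG estimator. Related devices appear in [14, 15, 6].

We also use several other known tools:

- nested variance reduction [16], which was combined with conditional gradient steps in [17];
- the generalized conditional gradient method [18];
- an outer proximal-point loop [2, 6];
- a regularizer that mixes entropy with a small logarithmic barrier [19];
- sketches that detect large slack changes, as in interior-point methods [20, 21].

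### C. Contribution

We develop a multilevel variance-reduced method (MVR) that solves (1) in time $\widetilde{\mathcal O}(mn+n\sqrt m/\epsilon)$. This improves the $\epsilon$-dependent term of [6] by a factor $\sqrt{m/n}$. Since $n\sqrt m/\epsilon\le mn+n/\epsilon^2$, it also removes the middle term of [8] and improves the last one. MVR returns both strategies.

| Method | Reference | Time for $m\ge n$, up to logarithms |
|---|---|---|
| Deterministic | [2, 3] | $mn/\epsilon$ |
| Stochastic | [4, 5] | $m/\epsilon^2$ |
| Variance-reduced | [6] | $mn+m\sqrt n/\epsilon$ |
| Ball acceleration (primal only) | [8] | $mn+m(n/\epsilon)^{2/3}+n/\epsilon^2$ |
| Interior point ($X=\Delta_n$) | [9] | $mn+n^{5/2}$ |
| MVR | Theorem 2.1 | $mn+n\sqrt m/\epsilon$ |

*Table I. Running times for dense matrix games.*

For example, if $m=n^{11/8}$ and $\epsilon=m^{-1/2}$, every earlier bound above is at least $n^{5/2}$, while ours equals the input size $n^{19/8}$ up to logarithms. For the minimum enclosing ball we obtain nearly linear time for all $\epsilon\ge1/m$.

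The gain concerns dense rectangular matrices. For square matrices our bound equals that of [6]. Earlier methods can be faster for sparse matrices, or when $\epsilon$ is very large or very small.

### D. Organization of the Paper

Section II gives the assumptions, the algorithm and the main results. Section III contains the proofs. Three standard facts are collected in the Appendix.

## II. Proposed Method

A proximal-point loop reduces (1) to $\widetilde{\mathcal O}(1+1/(\epsilon\sqrt m))$ subproblems. Each needs $\widetilde{\mathcal O}(m)$ stochastic steps, and we want to solve it in time $\widetilde{\mathcal O}(mn)$. We can therefore afford to revise the sampling weight of a row only polylogarithmically many times on average.

We achieve this by applying the momentum of [1] at every dyadic time scale. The penalty has a logarithmic tail, so its Bregman distance registers a constant-factor change in the weight of any row, however small that weight is. The negative terms created by the momentum then bound the number of revisions as well as the variance.

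**Assumption 1.** Either $X=\Delta_n$, $(p,q)=(1,\infty)$ and $\psi_X(x)=\ln n+\sum_jx_j\ln x_j$, or $X$ is the Euclidean unit ball, $p=q=2$ and $\psi_X(x)=\frac12\|x\|_2^2$. Moreover:

(i) $\|a_i\|_q+|c_i|\le1$ for all $i$.

(ii) $f$ is convex and continuous on $X$. For all $g\in\mathbb R^n$ and $\lambda\ge0$, the minimizer of $\langle g,x\rangle+\lambda f(x)+\psi_X(x)$ over $X$ can be computed in time $\mathcal O(n)$.

Part (ii) holds for linear $f$. On the ball it also holds for nonnegative multiples of $\|x\|_2^2$.

**Definition 2.1.** Let $Z\triangleq X\times[-1,1]$, with points $z=(x,\tau)$ and norm $\|\cdot\|\triangleq\|\cdot\|_p$. Let $B\triangleq[A,\,-\mathbf 1]$ have rows $b_i$. For $y\ge0$ put

$$J(z)\triangleq f(x)+\tau,\qquad \mathcal M(z,y)\triangleq J(z)+\langle y,Bz+c\rangle,\qquad \psi(z)\triangleq2\psi_X(x)+\tau^2 .$$

The set $Z$ has diameter at most 4. We have $\|b_i\|_q^2\le2$, and $\|Bz+c\|_\infty\le2$ on $Z$. The function $\psi$ is 1-strongly convex on $Z$, with $0\le\psi\le\Omega\triangleq2\ln n+2$.

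**Definition 2.2.** Let

$$\chi(s)\triangleq\begin{cases}e^s-1,&s\ge0,\\-\ln(1-s),&s<0,\end{cases}\qquad \Phi(s)\triangleq\frac1m\sum_{i=1}^m\chi(s_i).$$

A *subproblem* is the minimization over $Z$ of $F=P+h$, where $h$ is continuous and 1-strongly convex, and

$$P(z)=\Phi(s(z)),\qquad s(z)=u+\beta(Bz+c),\qquad u\in\mathbb R^m,\quad 0<\beta\le\sqrt m .$$

Its *weights* are $w(z)\triangleq\chi'(s(z))$. With $y(z)\triangleq w(z)/m$ we have $\nabla P(z)=\beta B^\top y(z)$.

**Definition 2.3 (Parameters).** Set

$$\Gamma=12+4\ln\frac{mn}\epsilon,\quad V=3\Gamma^2,\quad W=10V,\quad \gamma=\frac1{64Wm},\quad L=\Big\lceil\log_2\frac5\gamma\Big\rceil,\quad T=2^L,$$

$$\gamma_\ell=\frac{2^{-\ell}}{4L},\qquad \theta=\frac1{8L},\qquad N_\ell=576L^22^\ell .$$

Let $\Lambda_k=\sum_{j\le k}\beta_j$, where $\beta_1=1$ and

$$\beta_{k+1}=\min\{\sqrt m,\ \Lambda_k/\Gamma,\ \Gamma/\epsilon-\Lambda_k\}.$$

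Let $K$ be the first index with $\Lambda_K=\Gamma/\epsilon$, and let $S=\lceil\log_2(2KV/\gamma)\rceil$. Let $r$ be the least odd integer with $r\ge24\ln(8(m+n)TSK/\delta)$.

**Algorithm 1: MVR**

1. Set $\Lambda_0=0$, $u^0=\bar y^0=0$ and $\bar z^0=\arg\min_Z(\psi+J)$.
2. For $k=1,\dots,K$:
   - Form the subproblem with $u=u^{k-1}$, $\beta=\beta_k$ and $h=\psi+\Lambda_{k-1}\mathcal M(\cdot,\bar y^{k-1})+\beta_kJ$.
   - Starting from $z=\bar z^{k-1}$, repeat $z\gets\mathrm{Run}(z)$ $S$ times. Call the result $z^k$.
   - Set $u^k=u^{k-1}+\beta_k(Bz^k+c)$ and $y^k=\nabla\Phi(u^k)$.
   - Set $(\bar z^k,\bar y^k)=\Lambda_k^{-1}\sum_{j\le k}\beta_j(z^j,y^j)$.
3. Return $(\bar x^K,\ \bar y^K/\|\bar y^K\|_1)$, where $\bar x^K$ is the $x$-part of $\bar z^K$.

Within a run we put $z_t=z_0$ for $t<0$. The *anchor* of level $\ell\in\{0,\dots,L\}$ is the average over the last completed epoch of length $2^\ell$:

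$$\tilde z_{t,\ell}\triangleq2^{-\ell}\sum_{(\kappa-1)2^\ell<j\le\kappa2^\ell}z_j,\qquad \kappa=\lfloor t/2^\ell\rfloor. \tag{2}$$

Thus $\tilde z_{t,0}=z_t$ and $\tilde z_{t,L}=z_0$ for $0\le t<T$.

**Algorithm 2: Run$(z_0)$**

1. Compute $\hat w_L=w(z_0)$ and $g_L=\nabla P(z_0)$.
2. For $t=0,\dots,T-1$:
   - For $\ell=L-1,\dots,0$, if $2^\ell$ divides $t$, set $(\hat w_\ell,g_\ell)\gets\mathrm{Transfer}_\ell(\tilde z_{t,\ell+1},\tilde z_{t,\ell},\hat w_{\ell+1},g_{\ell+1})$.
   - Set $v_t=\arg\min_{v\in Z}\{\langle g_0,v\rangle+h(v)\}$.
   - Set $z_{t+1}=z_t+\gamma(v_t-z_t)+\sum_{\ell=1}^L\gamma_\ell(\tilde z_{t,\ell}-z_t)$.
3. Return $\frac1T\sum_{t=0}^{T-1}z_t$.

**Algorithm 3: Transfer$_\ell(z,z',\hat w,g)$**

1. Find $H=\{i:\hat\xi_i>\theta\}$, where $\hat\xi_i\triangleq\min\{1,\hat w_i\}\,|s_i(z')-s_i(z)|$.
2. Write $d_i\triangleq\frac\beta m(w_i(z')-w_i(z))b_i$. A *sample* is obtained by drawing $i$ with probability $\pi_i=\hat w_i/\|\hat w\|_1$. Its value is $d_i/\pi_i$ if $i\notin H$, and $0$ otherwise.
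3. Form $r$ independent means of $N_\ell$ independent samples each. Let $\hat d$ be their coordinatewise median.
4. Let $\hat w'_i=w_i(z')$ for $i\in H$, and $\hat w_i'=\hat w_i$ otherwise.
5. Return $\hat w'$ and $g'=g+\sum_{i\in H}d_i+\hat d$.

**Remark 2.1.** Since $\gamma+\sum_\ell\gamma_\ell\le1$, all iterates lie in $Z$. Also, $s(z)=\nabla\Phi^*(y(z))$ is affine in $z$, where $\Phi^*$ is the convex conjugate of $\Phi$. Hence each term $\gamma_\ell(\tilde z_{t,\ell}-z_t)$ moves the mirror image of the dual point toward its average over the previous epoch. This is the momentum of [1] for the distance-generating function $\Phi^*$.

**Remark 2.2 (Implementation).** Transfer must avoid scanning all rows. At the start of a run we build a balanced binary tree whose leaves are the rows, and draw independent uniform vectors $\zeta_i\in\{\pm r^{-1/2}\}^r$. For the current $\hat w$, each node $\nu$ stores the following sums over the leaves below it:

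$$\sum_{i\in\nu}\hat w_i\qquad\text{and}\qquad M_\nu=\sum_{i\in\nu}\min\{1,\hat w_i\}\,\zeta_ib_i^\top .$$

Building the tree from the leaves up costs $\mathcal O(mnr)$. Changing one weight costs $\mathcal O(nr\log m)$, and drawing an index from $\pi$ costs $\mathcal O(\log m)$.

To find $H$, start at the root. *Open* a node if $\|\beta M_\nu(z'-z)\|_2^2\ge\theta^2/2$, and examine the children of every opened node. At an opened leaf, test $\hat\xi_i>\theta$ exactly.

A single tree serves all levels. The changes that turn $\hat w_{\ell+1}$ into $\hat w_\ell$ are kept on a stack. Before levels $\ell,\dots,0$ are recomputed, their previous changes are undone, which restores $\hat w_{\ell+1}$.

We now state the main result, followed by two consequences.

**Theorem 2.1.** *Under Assumption 1, with probability at least $1-\delta$, MVR returns an $\epsilon$-saddle point of (1) in time*

$$\widetilde{\mathcal O}\Big(mn+\frac{n\sqrt m}\epsilon\Big).$$

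**Corollary 2.1.** *For $A\in[-1,1]^{m\times n}$, an $\epsilon$-saddle point of the zero-sum game $A$ can be computed with probability at least $1-\delta$ in time $\widetilde{\mathcal O}(mn+\sqrt{mn\min\{m,n\}}/\epsilon)$.*

**Corollary 2.2.** *Given $m$ points in $\mathbb R^n$, an enclosing ball with radius at most $1+\epsilon$ times the minimum can be computed with probability at least $1-\delta$ in time $\widetilde{\mathcal O}(mn+n\sqrt{m/\epsilon})$.*

**Remark 2.3.** On the ball, Theorem 2.1 is optimal up to logarithms for $m^{-1/2}\le\epsilon\le\frac13n^{-1/2}$. The following argument is of the kind used in [5].

Take $f=0$ and $c=0$. Let the rows be independent uniformly random coordinate vectors, and then replace a uniformly random row $i^*$ by zero. A gap of at most $\epsilon$ forces $\|A^\top y\|_2\le\epsilon$. Hence $1-y_{i^*}=\|A^\top y\|_1\le\frac13$, so the output identifies $i^*$.

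Run an algorithm that reads at most $Q$ entries on the matrix before the replacement. At most $2Q/n$ rows receive more than $n/2$ reads. A new read in a row with at most $n/2$ earlier reads finds the nonzero entry with probability at most $2/n$. So at most $4Q/n$ nonzero entries are found in expectation. The replacement changes the run only if the entry of row $i^*$ is found. The success probability is therefore at most $(4Q/n+1)/m$, and constant success probability requires $Q$ of order $mn$.

## III. Convergence Analysis

We begin with the quantities used to analyze a subproblem.

**Definition 3.1.** For a subproblem and $z,z'\in Z$, let

$$\mathbf D(z',z)\triangleq P(z')-P(z)-\langle\nabla P(z),z'-z\rangle,$$

$$E(z)\triangleq F(z)-\min_ZF,\qquad G(z)\triangleq F(z)-\min_{v\in Z}\{F(v)-\mathbf D(v,z)\},$$

$$\rho(z,z')^2\triangleq\frac1m\sum_{i=1}^m\Big[\big(\sqrt{w_i(z)}-\sqrt{w_i(z')}\big)^2+\min\Big\{1,\ln^2\frac{w_i(z')}{w_i(z)}\Big\}\Big].$$

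We call $z$ a *warm start* if $E(z)\le V$ and $\|y(z)\|_1\le V$. We write $\mathcal S\triangleq\{z\in Z:E(z)\le\frac54V\}$.

Since $\mathbf D\ge0$, we have $G\ge E$. The set $\mathcal S$ is convex. The function $\rho$ is an $\ell_2$-combination of pseudometrics, so it obeys the triangle inequality.

The next definition collects all the probabilistic requirements.

**Definition 3.2.** The *ideal execution* is MVR with every set $H$ computed directly from its definition. Let $\mathcal E$ be the event that every Transfer call of the ideal execution satisfies

$$\Big|\hat d_j-\sum_{i\notin H}d_{ij}\Big|\le\frac{2\sigma_j}{\sqrt{N_\ell}}\quad\text{for every coordinate }j, \tag{3}$$

$$\frac12\sum_{i\in\nu}\hat\xi_i^2\le\|\beta M_\nu(z'-z)\|_2^2\le\frac32\sum_{i\in\nu}\hat\xi_i^2\quad\text{for every node }\nu. \tag{4}$$

Here $\sigma_j^2$ is the second moment of coordinate $j$ of one sample, conditional on the inputs of the call.

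**Lemma 3.1.** *We have $\mathbb P(\mathcal E)\ge1-\delta$. On $\mathcal E$, the implementation of Remark 2.2 coincides with the ideal execution.*

*Proof.* There are at most $2TSK$ calls. Conditional on the past, (3) fails for a given coordinate with probability at most $e^{-r/8}$, by Lemma 4.1(b).

The ideal execution does not use the vectors $\zeta_i$. Conditional on that whole execution, (4) fails for a given call and node with probability at most $2e^{-r/24}$, by Lemma 4.1(c). The tree has fewer than $2m$ nodes, so the total failure probability is at most $2TSK(4m+n+1)e^{-r/24}\le\delta$.

Under (4), every node containing an element of $H$ is opened, and the exact test rejects all other leaves. The search thus returns exactly $H$. Induction over the calls shows that the two executions coincide. ∎

From now on we work on $\mathcal E$, and the analysis is deterministic. We first record the properties of the penalty.

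**Lemma 3.2.** *Let $s,s'\in\mathbb R$, and put $w=\chi'(s)$, $w'=\chi'(s')$, $\lambda=|\ln(w'/w)|$, $\xi=\min\{1,w\}|s'-s|$ and $D=\chi(s')-\chi(s)-w(s'-s)$. Then:*

*(a) $D\ge(\sqrt{w'}-\sqrt w)^2$ and $D\ge\frac13\min\{1,\lambda^2\}$.*

*(b) If $\xi\le\frac12$, then $\lambda\le2\xi$. If $\lambda\le1$, then $\xi\le2\lambda$.*

*(c) If $|s'-s|\le\ln2$, then $D\le w(s'-s)^2$.*

*Proof.* The function $\chi$ is twice continuously differentiable, with $\chi''=\min\{\chi',(\chi')^2\}$. Substituting $a=\chi'$ gives

$$D=\int_w^{w'}(a-w)\max\{a^{-1},a^{-2}\}\,da .$$

Keeping $a^{-1}$, and using $\ln t\le2(\sqrt t-1)$, yields

$$D\ge w'-w-w\ln(w'/w)\ge(\sqrt{w'}-\sqrt w)^2.$$

Keeping $a^{-2}$ yields $D\ge e^t-1-t$ with $t=\ln(w/w')$. For $|t|\le1$ this is at least $t^2/2+t^3/6\ge t^2/3$, and it increases as $t$ moves away from zero. This proves (a).

Next, $s'-s=\int_{\ln w}^{\ln w'}\max\{1,e^{-a}\}\,da$. At distance $t$ from $\ln w$, the integrand is within a factor $e^t$ of $1/\min\{1,w\}$. Hence $1-e^{-\lambda}\le\xi\le e^\lambda-1$, which gives (b).

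Finally, $\ln\chi'$ is 1-Lipschitz. Under the hypothesis of (c), we therefore have $\chi''\le\chi'\le2w$ between $s$ and $s'$, and Taylor's formula applies. ∎

**Lemma 3.3.** *For every subproblem, $\rho(z,z')^2\le4\mathbf D(z',z)$. If the subproblem has a warm start, then every $z\in\mathcal S$ satisfies $\|y(z)\|_1\le W$ and*

$$\mathbf D(z',z)\le2Wm\|z'-z\|^2\qquad\text{whenever }\|z'-z\|\le8\gamma. \tag{5}$$

*Proof.* The first claim follows by averaging Lemma 3.2(a) over the rows.

Let $z^*$ minimize $F$. Its optimality condition and Lemma 3.2(a) give

$$E(z)\ge\mathbf D(z,z^*)\ge\big\|\sqrt{y(z)}-\sqrt{y(z^*)}\big\|_2^2 .$$

Applied to the warm start, this shows $\|\sqrt{y(z^*)}\|_2\le2\sqrt V$. Applied to $z\in\mathcal S$, it then shows $\|y(z)\|_1\le(2+\sqrt{5/4})^2V\le W$.

Finally, $\|s(z')-s(z)\|_\infty\le\sqrt{2m}\,\|z'-z\|$, which is at most $\ln2$ when $\|z'-z\|\le8\gamma$. Lemma 3.2(c) gives (5). ∎

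The next lemma bounds both the error and the cost of a Transfer call by the same quantity $\rho^2$.

**Lemma 3.4.** *Consider a call $\mathrm{Transfer}_\ell(z,z',\hat w,g)$ with $\|y(z)\|_1\le W$ and $\|\ln\hat w-\ln w(z)\|_\infty\le\alpha\le\frac12$. Then:*

*(a) $\|\ln\hat w'-\ln w(z')\|_\infty\le\alpha+\frac1{2L}$.*

*(b) $\|(g'-\nabla P(z'))-(g-\nabla P(z))\|_q^2\le\frac{mW}{3L^2}\,2^{-\ell}\rho(z,z')^2$.*

*(c) The call, including the later undoing of its changes, takes time $\widetilde{\mathcal O}\big(n2^\ell+mn\,\rho(z,z')^2\big)$.*

*Proof.* Write $w=w(z)$ and $w'=w(z')$, and define $\xi_i,\lambda_i$ as in Lemma 3.2. Then $\hat w_i$ and $\hat\xi_i$ are within a factor 2 of $w_i$ and $\xi_i$, respectively.

(a) If $i\notin H$, then $\xi_i\le2\theta\le\frac12$, so $\lambda_i\le4\theta=\frac1{2L}$ by Lemma 3.2(b). If $i\in H$, the new weight is exact.

(b) For $i\notin H$ we have $w_i'\le2w_i$. Hence $(\sqrt{w_i'}+\sqrt{w_i})^2\le6w_i\le12\hat w_i$. Since $\|\hat w\|_1\le2mW$ and $\beta^2\le m$,

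$$\sigma_j^2=\frac{\beta^2\|\hat w\|_1}{m^2}\sum_{i\notin H}\frac{(w_i'-w_i)^2}{\hat w_i}B_{ij}^2\le24W\sum_i\big(\sqrt{w_i'}-\sqrt{w_i}\big)^2B_{ij}^2 .$$

Take the maximum over $j$ if $q=\infty$, and the sum if $q=2$. In both cases $\|\sigma\|_q^2\le48mW\rho(z,z')^2$.

As $\sum_id_i=\nabla P(z')-\nabla P(z)$, the vector in (b) equals $\hat d-\sum_{i\notin H}d_i$. By (3), its squared norm is at most $4\|\sigma\|_q^2/N_\ell$, which gives the claim.

(c) Let $C=\sum_i\min\{1,\hat\xi_i^2/\theta^2\}$. Lemma 3.2(b) gives $\min\{1,\hat\xi_i\}\le4\min\{1,\lambda_i\}$, so

$$|H|\le C\le16\theta^{-2}m\,\rho(z,z')^2 .$$

By (4), an opened node has $\sum_{i\in\nu}\hat\xi_i^2\ge\theta^2/3$, so its leaves contribute at least $\frac13$ to $C$. Thus at most $3C$ nodes are opened at each depth. The search, the exact terms and the weight changes together cost $\mathcal O((1+C)nr\log m)$. The samples and medians cost $\mathcal O(rN_\ell(n+\log m))$. ∎

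We now analyze one step of Algorithm 2. With $g_0$ denoting the estimate used at step $t$, define

$$e_t\triangleq\|g_0-\nabla P(z_t)\|_q,\qquad Q_t\triangleq\sum_{\ell=0}^{L-1}2^{-\ell}\rho(\tilde z_{t,\ell},\tilde z_{t,\ell+1})^2 .$$

**Lemma 3.5.** *For $0\le t<T$,*

$$\|v_t-z_t\|^2\le4G(z_t)+2e_t^2, \tag{6}$$

$$\begin{aligned}E(z_{t+1})-E(z_t)\le{}&-\gamma G(z_t)+\frac\gamma2e_t^2-\frac{Q_t}{96L}+\mathbf D(z_{t+1},z_t)\\&+\sum_{\ell=1}^L\gamma_\ell\big(E(\tilde z_{t,\ell})-E(z_t)\big).\end{aligned} \tag{7}$$

*Proof.* Let $F_t\triangleq F-\mathbf D(\cdot,z_t)$. This function equals $\langle\nabla P(z_t),\cdot\rangle+h$ up to a constant, so it is 1-strongly convex. Its minimizer $v^*$ satisfies $F_t(v^*)=F(z_t)-G(z_t)$.

Lemma 4.1(a) gives $\|z_t-v^*\|^2\le2G(z_t)$. Applying it both to $F_t$ and to the function minimized by $v_t$ gives

$$\tfrac12\|v_t-v^*\|^2\le F_t(v_t)-F_t(v^*)\le e_t\|v_t-v^*\|-\tfrac12\|v_t-v^*\|^2\le\tfrac12e_t^2 .$$

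Hence $\|v_t-v^*\|\le e_t$, and (6) follows.

We have $F(z_{t+1})=F_t(z_{t+1})+\mathbf D(z_{t+1},z_t)$. Put $D_\ell=\mathbf D(\tilde z_{t,\ell},z_t)$. Jensen's inequality for $F_t$ yields

$$F_t(z_{t+1})\le F(z_t)-\gamma G(z_t)+\frac\gamma2e_t^2+\sum_{\ell=1}^L\gamma_\ell\big(F(\tilde z_{t,\ell})-F(z_t)-D_\ell\big).$$

The triangle inequality through $z_t$ and Lemma 3.3 give $\rho(\tilde z_{t,\ell},\tilde z_{t,\ell+1})^2\le8(D_\ell+D_{\ell+1})$. Since $D_0=0$,

$$Q_t\le24\sum_{\ell=1}^L2^{-\ell}D_\ell=96L\sum_{\ell=1}^L\gamma_\ell D_\ell .$$

Combining these relations proves (7). ∎

Summing (7) gives both the convergence rate and the running time of a run.

**Lemma 3.6.** *Suppose the subproblem has a warm start and $E(z_0)\le V$. Then $\mathrm{Run}(z_0)$ takes time $\widetilde{\mathcal O}(mn)$ and returns $z$ with $E(z)\le E(z_0)/2$. After $S$ successive runs, the output satisfies $G(z)\le1/K$.*

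*Proof.* We prove by induction on $t'\in\{0,\dots,T\}$ that

$$E(z_{t'})+\sum_{t<t'}\Big(\frac\gamma2G(z_t)+\frac{Q_t}{192L}\Big)\le\frac54E(z_0). \tag{8}$$

All sums over $t$ start at $0$. The case $t'=0$ is trivial. If (8) holds for all smaller indices, then the iterates and anchors with $t<t'$ lie in $\mathcal S$. We bound the three error terms in (7).

*Gradient error.* Whenever level $\ell+1$ is recomputed, so is level $\ell$. Hence at step $t$ the pair $(\hat w_\ell,g_\ell)$ is the output of a call on the current anchors and the current pair of level $\ell+1$. Level $L$ is exact. Downward induction with Lemma 3.4(a) gives

$$\|\ln\hat w_\ell-\ln w(\tilde z_{t,\ell})\|_\infty\le\frac{L-\ell}{2L},$$

so Lemma 3.4 applies to every call. Adding the $L$ errors of part (b) and using the Cauchy–Schwarz inequality,

$$\gamma e_t^2\le\gamma L\cdot\frac{mW}{3L^2}Q_t=\frac{Q_t}{192L}. \tag{9}$$

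*Step lengths.* Put $\mu_t=\|z_{t+1}-z_t\|$, so that $\mu_t=0$ for $t<0$. Every index $j$ in (2) satisfies $0\le t-j<2^{\ell+1}$. Therefore

$$\mu_t\le\gamma\|v_t-z_t\|+\sum_{\ell=1}^L\gamma_\ell\sum_{j=1}^{2^{\ell+1}}\mu_{t-j}.$$

The coefficients of the delayed terms sum to $\frac12$. Taking the maximum over $t<t'$ gives $\mu_t\le8\gamma$. Taking the Euclidean norm over $t<t'$ gives $\sum\mu_t^2\le4\gamma^2\sum\|v_t-z_t\|^2$. By (5), (6) and the choice of $\gamma$,

$$\sum_{t<t'}\mathbf D(z_{t+1},z_t)\le\sum_{t<t'}\Big(\frac\gamma2G(z_t)+\frac\gamma4e_t^2\Big). \tag{10}$$

*Anchor values.* Each level-$\ell$ anchor is used for at most $2^\ell$ steps. The epochs averaged by the anchors with $t<t'$ are disjoint subsets of $\{1-2^\ell,\dots,t'-1\}$. Since $E$ is convex and nonnegative,

$$\sum_{t<t'}E(\tilde z_{t,\ell})\le2^\ell E(z_0)+\sum_{t<t'}E(z_t).$$

The last terms of (7) thus sum to at most $\sum_{\ell=1}^L\gamma_\ell2^\ell E(z_0)=E(z_0)/4$.

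Summing (7) over $t<t'$ and inserting this bound, (10) and (9) proves (8).

Now take $t'=T$. By convexity, $G\ge E$ and $\gamma T\ge5$, the output satisfies

$$E(z)\le\frac1T\sum_{t<T}G(z_t)\le\frac{5E(z_0)}{2\gamma T}\le\frac{E(z_0)}2 .$$

For the running time, note that the two anchors of a level-$\ell$ call stay fixed for the $2^\ell$ steps that the call serves. Hence, by (8),

$$\sum_{\text{calls}}\rho(z,z')^2=\sum_{t<T}Q_t\le240LV,\qquad \sum_{\text{calls}}2^\ell=LT .$$

Since $T=\widetilde{\mathcal O}(m)$, Lemma 3.4(c) shows that all calls together cost $\widetilde{\mathcal O}(mn)$. Initialization has the same cost. With running sums for the anchors, the remaining work is $\mathcal O(nL)$ per step.

Finally, let $z\in\mathcal S$ and let $v^*$ minimize $F-\mathbf D(\cdot,z)$. By Jensen's inequality, (5) and $\|v^*-z\|^2\le2G(z)$,

$$0\le E(z+\gamma(v^*-z))\le E(z)-\gamma G(z)+4Wm\gamma^2G(z).$$

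Thus $G(z)\le2E(z)/\gamma$. After $S$ runs, $E(z)\le2^{-S}V\le\gamma/(2K)$, which gives the last claim. ∎

It remains to show that the outer loop converges and supplies its own warm starts.

**Lemma 3.7.** *The point $\bar z^0$ is a warm start for the first subproblem. Let $1\le k\le K$, and suppose that $G(z^j)\le1/K$ in subproblem $j$ for every $j\le k$. Then*

$$\operatorname{Gap}\big(\bar x^k,\ \bar y^k/\|\bar y^k\|_1\big)\le\Gamma/\Lambda_k .$$

*If $k<K$, then $\bar z^k$ is a warm start for subproblem $k+1$.*

*Proof.* In the first subproblem $\|s(z)\|_\infty\le2$. So $\|y(z)\|_1\le e^2$, and $P$ varies by less than 8 on $Z$. Since $\bar z^0$ minimizes $h$, it is a warm start.

We next record two groups of elementary bounds. Let $\mathcal L^*$ be the value of (1), and put $\underline{\mathcal M}(y)=\min_Z\mathcal M(\cdot,y)$. The terms of $\mathcal M$ that involve $\tau$ have minimum $-|1-\|y\|_1|$. Since $\|Ax+c\|_\infty\le1$, for all nonzero $y\ge0$ and all $z=(x,\tau)\in Z$,

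$$\underline{\mathcal M}(y)\le\min_{X}\mathcal L\Big(\cdot,\frac y{\|y\|_1}\Big)\le\mathcal L^*\le\max_{\Delta_m}\mathcal L(x,\cdot)=J(z)+\max_i(Bz+c)_i. \tag{11}$$

Let $\Gamma_0=1+\ln m+\ln(1+2\Gamma/\epsilon)$. As $\ln(3\Gamma)\le\Gamma/2$, we have $\Gamma_0+\Omega+1\le\Gamma$. Every argument $s$ of $\Phi$ in any subproblem satisfies $\|s\|_\infty\le2\Gamma/\epsilon$. For such $s$,

$$\chi'(s_i)-1-\ln(1+2\Gamma/\epsilon)\le\chi(s_i)\le\chi'(s_i),\qquad \chi'(s_i)\ge e^{s_i}.$$

Writing $Y=\|\nabla\Phi(s)\|_1$ and using $\ln Y\le Y/2$, we obtain

$$\max_is_i\le\ln(mY),\qquad -\Gamma_0\le\Phi(s)\le Y,\qquad \Phi(s)\ge\max_is_i+\frac Y2-\Gamma_0. \tag{12}$$

*The gap.* Put $\Psi_j=\min_Z\{\psi+\Lambda_j\mathcal M(\cdot,\bar y^j)\}$. In subproblem $j$, the function $F-\mathbf D(\cdot,z^j)$ equals $\psi+\Lambda_j\mathcal M(\cdot,\bar y^j)$ up to a constant. Hence

$$\begin{aligned}\Psi_j&=\psi(z^j)+\Lambda_{j-1}\mathcal M(z^j,\bar y^{j-1})+\beta_j\mathcal M(z^j,y^j)-G(z^j)\\&\ge\Psi_{j-1}+\beta_jJ(z^j)+\langle\nabla\Phi(u^j),u^j-u^{j-1}\rangle-1/K\\&\ge\Psi_{j-1}+\beta_jJ(z^j)+\Phi(u^j)-\Phi(u^{j-1})-1/K .\end{aligned}$$

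Sum over $j\le k$. Using $\Psi_0\ge0$, $\Phi(0)=0$ and the convexity of $J$,

$$\Phi(u^k)+\Lambda_kJ(\bar z^k)\le\Psi_k+1\le\Lambda_k\underline{\mathcal M}(\bar y^k)+\Omega+1. \tag{13}$$

Recall that $u^k=\Lambda_k(B\bar z^k+c)$. Inserting the two lower bounds on $\Phi$ from (12) into (13), and using (11), gives

$$\Lambda_k\operatorname{Gap}\Big(\bar x^k,\frac{\bar y^k}{\|\bar y^k\|_1}\Big)+\frac{\|y^k\|_1}2\le\Gamma,\qquad \Lambda_k\big(J(\bar z^k)-\underline{\mathcal M}(\bar y^k)\big)\le\Gamma. \tag{14}$$

This proves the gap bound. Since (14) also holds at all earlier indices, $\|y^k\|_1$ and $\|\bar y^k\|_1$ are at most $2\Gamma$. By (12), $\max_iu_i^k\le\ln(2m\Gamma)\le\Gamma$.

*The warm start.* Consider subproblem $k+1$, and abbreviate $\Lambda=\Lambda_k$, $\beta=\beta_{k+1}$, $\bar z=\bar z^k$ and $\bar y=\bar y^k$. We have $s(\bar z)=(1+\beta/\Lambda)u^k\le u^k+\mathbf 1$, because $\beta/\Lambda\le1/\Gamma$. As $\ln\chi'$ is increasing and 1-Lipschitz,

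$$P(\bar z)\le\|y(\bar z)\|_1\le e\|y^k\|_1\le6\Gamma\le V .$$

Also $\Lambda\mathcal M(\bar z,\bar y)=\Lambda J(\bar z)+\langle\bar y,u^k\rangle\le\Lambda J(\bar z)+2\Gamma^2$. Therefore

$$F(\bar z)\le6\Gamma+\Omega+2\Gamma^2+(\Lambda+\beta)J(\bar z). \tag{15}$$

For any $z\in Z$, let $z'=(\Lambda\bar z+\beta z)/(\Lambda+\beta)$, so that $s(z)=(\Lambda+\beta)(Bz'+c)$. By (11), (12) and the convexity of $J$,

$$P(z)\ge(\Lambda+\beta)\underline{\mathcal M}(\bar y)-\Lambda J(\bar z)-\beta J(z)-\Gamma_0 .$$

Adding $h(z)\ge\Lambda\underline{\mathcal M}(\bar y)+\beta J(z)$ yields

$$\min_ZF\ge(2\Lambda+\beta)\underline{\mathcal M}(\bar y)-\Lambda J(\bar z)-\Gamma_0.$$

Subtract this from (15). By (14), $\beta\le\Lambda$ and $\Gamma\ge12$,

$$E(\bar z)\le2\Gamma^2+7\Gamma+(2\Lambda+\beta)\big(J(\bar z)-\underline{\mathcal M}(\bar y)\big)\le2\Gamma^2+10\Gamma\le V. \qquad∎$$

We can now prove the results of Section II.

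**Proof of Theorem 2.1.** By Lemma 3.1 it suffices to argue on $\mathcal E$. Induction on $k$, alternating Lemmas 3.7 and 3.6, shows that every subproblem begins at a warm start and ends with $G(z^k)\le1/K$. Lemma 3.7 then bounds the final gap by $\Gamma/\Lambda_K=\epsilon$.

Forming subproblem $k$ takes time $\mathcal O(mn)$. Its function $h$ equals $\psi+\Lambda_kf$ plus an affine function, so each $v_t$ costs $\mathcal O(n)$ by Assumption 1(ii). By Lemma 3.6, an outer iteration costs $\widetilde{\mathcal O}(mn)$.

Every outer iteration other than the first and the last either adds $\sqrt m$ to $\Lambda_k$ or multiplies it by $1+1/\Gamma$. Hence

$$K\le2+2\Gamma\ln\frac\Gamma\epsilon+\frac\Gamma{\epsilon\sqrt m}.$$

The total time is $\widetilde{\mathcal O}(mnK)=\widetilde{\mathcal O}(mn+n\sqrt m/\epsilon)$. ∎

**Proof of Corollary 2.1.** If $m\ge n$, apply Theorem 2.1 to $A$. Otherwise apply it to $-A^\top$, which exchanges the players and preserves the gap. ∎

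**Proof of Corollary 2.2.** We use a standard restart argument. The case of coincident points is trivial. Otherwise translate and scale so that $p_1=0$ and $\max_i\|p_i\|_2=1$. The optimal radius then lies in $[\frac12,1]$. The function $U(o)=\max_i\frac12\|o-p_i\|_2^2$ is 1-strongly convex, and its minimizer $o^*$ satisfies $\|o^*\|_2\le1$ and $U(o^*)\ge\frac18$.

Start from $o_0=0$, and suppose $\|o_j-o^*\|_2\le R\triangleq2^{-j}$. For $x$ in the unit ball,

$$\frac{U(o_j+Rx)-U(o_j)}{6R}=\frac R{12}\|x\|_2^2+\max_i\{\langle a_i,x\rangle+c_i\},$$

where $a_i=(o_j-p_i)/6$ and $c_i=(\frac12\|o_j-p_i\|_2^2-U(o_j))/(6R)$.

Here $\|a_i\|_2\le\frac13$ and $\max_ic_i=0$. Replacing each $c_i$ by $\max\{c_i,-\frac23\}$ therefore leaves the maximum unchanged on the ball, and makes Assumption 1 hold.

Apply Theorem 2.1 with accuracy $R/48$, and let $o_{j+1}=o_j+Rx$ for the returned $x$. Then $U(o_{j+1})-U(o^*)\le R^2/8$, so $\|o_{j+1}-o^*\|_2\le R/2$.

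Stop after the first round with $R^2\le\epsilon$. At that point $U(o_{j+1})\le(1+\epsilon)U(o^*)$, and the ball with center $o_{j+1}$ and radius $\sqrt{2U(o_{j+1})}$ is as required. There are $\mathcal O(\log(2/\epsilon))$ rounds, each with accuracy parameter at least $\sqrt\epsilon/96$. Dividing $\delta$ among them gives the claimed bound. ∎

## IV. Appendix

The following facts are standard.

**Lemma 4.1.**

*(a) If $v^*$ minimizes a 1-strongly convex function $\phi$ over a convex set $Z$, then $\phi(v)\ge\phi(v^*)+\frac12\|v-v^*\|^2$ for all $v\in Z$.*

*(b) Let a real random variable have second moment $\sigma^2$, and let $r$ be odd. The median of $r$ independent means, each of $N$ independent copies, is within $2\sigma/\sqrt N$ of the expectation with probability at least $1-e^{-r/8}$.*

*(c) Let $\zeta_1,\dots,\zeta_m$ be independent and uniform in $\{\pm r^{-1/2}\}^r$. For each fixed $a\in\mathbb R^m$, with probability at least $1-2e^{-r/24}$,*

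$$\tfrac12\|a\|_2^2\le\Big\|\sum_ia_i\zeta_i\Big\|_2^2\le\tfrac32\|a\|_2^2 .$$

Part (b) follows from the inequalities of Chebyshev and Hoeffding. Part (c) is the random-sign Johnson–Lindenstrauss bound of [22] with distortion $\frac12$.
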